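# Inhomogeneous Einstein metrics on ℂPⁿ for every n ≥ 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that ℂPⁿ carries at least ⌊n/2⌋−1 pairwise non-homothetic inhomogeneous Einstein metrics for every n ≥ 4. Such metrics were previously known only for 3 ≤ n ≤ 7, by a computer-assisted proof. Our proof uses a maximum principle and the Brouwer degree, and needs no computer.

## 1. Introduction

In 1965 Berger asked whether ℂPⁿ has an Einstein metric other than the Fubini–Study metric (see [CR, §1]). Ziller [Z] found a second homogeneous Einstein metric for odd n ≥ 3, and showed that there are no further homogeneous ones. Cao-Labora and Rodríguez-Vázquez [CR] used interval arithmetic to construct one inhomogeneous, SO(n+1)-invariant Einstein metric for each n ∈ {3,…,7}. Their numerical search found none for n ≥ 8. Local solutions and obstructions for several actions are given in [AGG].

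To my knowledge, no inhomogeneous example was known for any n ≥ 8, and Berger's question was open for all even n ≥ 8.

**Theorem.** *Let a ≥ 1, ℓ ≥ 0 and n = 2a+ℓ+2. Then ℂPⁿ admits an inhomogeneous Einstein metric of positive scalar curvature that is invariant under Sp(a+1)×U(ℓ+1). For fixed n, different values of a give non-homothetic metrics, and none is homothetic to a metric of [CR].*

*In particular, for every n ≥ 4, ℂPⁿ carries at least ⌊n/2⌋−1 pairwise non-homothetic inhomogeneous Einstein metrics.*

Thus Berger's question has an affirmative answer for all n ≥ 3, and the number of Einstein metrics on ℂPⁿ is unbounded in n. With the case n = 3 of [CR], every ℂPⁿ with n ≥ 3 has an inhomogeneous Einstein metric. We do not treat n = 2, where an example could not have cohomogeneity one [Br].

**Method.** The Einstein equations for the ratios of the four metric coefficients form a cooperative system. Hence solutions with monotone ratios form an open subset of all solutions. We show that this subset stays compact while the dimensions in the equations are deformed as real parameters. At the end of the deformation the system is triangular, and the monotone solutions have total degree ±1.

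Separating monotone from non-monotone solutions in a degree argument is an idea from the theory of travelling waves [VVV]. Matching at the orbit of maximal volume follows [Bö, CR], and the test for inhomogeneity is that of [CR]. For ℓ = 0, non-compact metrics with our principal orbit were studied in [Chi].

Sections 2–5 treat ℓ ≥ 1, and Section 6 treats ℓ = 0. The letter K denotes positive constants, uniform over the family under discussion.

## 2. The equations

### The ansatz

Write ℂPⁿ = P(ℍ^{a+1}⊕ℂ^{ℓ+1}). The group Sp(a+1)×U(ℓ+1) has singular orbits ℂP^ℓ and ℂP^{2a+1}, and principal orbit (S^{4a+3}×S^{2ℓ+1})/S¹.

Write the round metrics of the two spheres as $\eta_1^2+\eta_2^2+\eta_3^2+h_1$ and $\eta^2+h_2$. Here the 1-forms are dual to the Hopf fields, and $\eta_1,\eta$ correspond to the complex scalars. Consider
$$\mathbf g=dt^2+c^2(\eta_1-\eta)^2+b^2(\eta_2^2+\eta_3^2)+f^2h_1+g^2h_2,\qquad 0<t<T. \tag{1}$$

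The principal orbit is a circle bundle over ℂP^{2a+1}×ℂP^ℓ, and ℂP^{2a+1} fibres over ℍP^a. The four isotropy summands are inequivalent, of dimensions $1,\,2,\,p=4a,\,q=2\ell$. The submersion formulas [Be, Ch. 9] give the Ricci eigenvalues of the orbit:
$$r_c=c^2\Big(\frac2{b^4}+\frac p{f^4}+\frac q{g^4}\Big),\qquad r_b=\frac4{b^2}+\frac{pb^2}{f^4}-\frac{2c^2}{b^4},$$
$$r_f=\frac{p+8}{f^2}-\frac{4b^2}{f^4}-\frac{2c^2}{f^4},\qquad r_g=\frac{q+2}{g^2}-\frac{2c^2}{g^4}.$$

### A deformation

Put
$$x=\log\frac fb,\quad y=\log\frac bc,\quad z=\log\frac gc,\qquad X=e^{-2x},\quad Y=e^{-2y},\quad Z=e^{-2z}.$$
Let $\theta=(d,p,q)$ range over the polygonal path
$$\mathcal P:\quad(1,4a,2\ell)\longrightarrow(1,0,2)\longrightarrow(0,0,2).$$
On $\mathcal P$ we have $q\ge2$, and either $d=1$ or $(p,q)=(0,2)$. Define $r_i=R_i/c^2$ by
$$R_c=Y^2(2+pX^2)+qZ^2,\qquad R_b=Y(2+2d+pX^2-2dY),$$
$$R_g=Z(q+2d-2dZ),\qquad R_f=R_b-Y\Phi,$$
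where
$$\Phi(X,Y)=\tfrac{1+d}2(1-X)\,\psi(X,Y),\qquad \psi(X,Y)=4-(p+4)X-2Y(1+X).$$
For $d=1$ these agree with the formulas above, and $R_f=XY(p+8-4X-2XY)$.

Let $(d_c,d_b,d_f,d_g)=(d,2,p,q)$ and $m=\sum d_i$. For $i\in\{c,b,f,g\}$ put $L_i=(\log i)'$, and set
$$V=c^db^2f^pg^q,\quad H=\frac{V'}V,\quad |L|^2=\sum d_iL_i^2,\quad S=\sum d_ir_i,\quad \Delta u=\frac{(Vu')'}V.$$
We may multiply $V$ by a constant whenever convenient. We study the system
$$\Delta\log i=r_i-\lambda,\qquad i\in\{c,b,f,g\}, \tag{2}$$
with $\lambda=m$ except when rescaling. It implies
$$\begin{aligned}b^2\Delta x&=-\Phi(X,Y),\\ c^2\Delta y&=Y(1-Y)(2+2d+pX^2)-qZ^2,\\ c^2\Delta z&=(q+2d)Z(1-Z)-Y^2(2+pX^2).\end{aligned}\tag{3}$$

### The two ends

Put $\gamma=1+d$, $D_-=d+2+p$, $D_+=d+q$, and define $\sigma_\pm\geq1$ by
$$\sigma_-^2=\frac{2+p}{D_--1},\qquad \sigma_+^2=\frac q{D_+-1}.$$
Write $\rho=T-t$. The estimates in the next lemma are understood to hold also after one application of $t\partial_t$ or $\rho\partial_\rho$.

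**Lemma 1.** *(a) For each $\alpha=(\kappa,w_2,w_1)\in(0,\infty)\times\mathbb R^2$, system (2) has a unique solution near $t=0$ with*
$$\log\frac b{\sigma_-t}=O(t^\gamma),\quad\log(\kappa g^2)=O(t^\gamma),\quad x=w_1t^\gamma+O(t^{2\gamma}),\quad y=w_2t^\gamma+O(t^{2\gamma}).$$
*(b) For each $\beta=(\kappa_+,w_3,x_+)\in(0,\infty)\times\mathbb R^2$, it has a unique solution near $\rho=0$ with*
$$\log\frac g{\sigma_+\rho}=O(\rho^\gamma),\quad\log(\kappa_+b^2)=O(\rho^\gamma),\quad x=x_++O(\rho^\gamma),\quad z=w_3\rho^\gamma+O(\rho^{2\gamma}).$$
*The intervals and constants are uniform for $\theta\in\mathcal P$ and bounded $\lambda,\kappa,\kappa_+,w_i,e^{-2x_+}$. The solutions depend continuously on all parameters. For fixed $\theta$ they depend smoothly on $\alpha,\beta$, and the estimates may be differentiated in these parameters. If $d=1$, the displayed functions are even and analytic in $t$, respectively $\rho$.*

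*Proof.* For (a), write $D=D_-$, $\sigma=\sigma_-$, $\partial=t\partial_t$, $U=\log(b/\sigma t)$ and $v=\frac12\log(\kappa g^2)$. Let $\xi$ consist of $x,y,v,U$ and their $\partial$-derivatives. Then
$$t^2\Delta=\partial^2+(D-1+D\,\partial U+p\,\partial x-d\,\partial y+q\,\partial v)\,\partial.$$
On $\mathcal P$ we have $\sigma^{-2}(1+d)(p+4)=2\sigma^{-2}(2+2d+p)=\gamma(\gamma+D-1)$. So (2) becomes
$$\begin{aligned}(\partial-\gamma)(\partial+\gamma+D-1)x&=N_1,\\ (\partial-\gamma)(\partial+\gamma+D-1)y&=N_2+t^4F_2,\\ \partial(\partial+D-1)v&=N_3+t^2F_3,\\ (\partial+1)(\partial+2D-2)U&=\Lambda(x,y,\partial x,\partial y,\partial v)+N_4+t^2F_4.\end{aligned}$$
Here $\Lambda$ is linear, the $N_i(\xi)=O(|\xi|^2)$ are analytic, and the $F_i$ are analytic in $(\xi,t^2,\kappa,\lambda)$.

The operator $\partial-k$ has the right inverse $h\mapsto\int_0^1s^{-k-1}h(st)\,ds$, which is bounded on functions of size $O(t^{k'})$ when $k'>k$. Invert the first two equations with $k'=2\gamma$ and add $w_1t^\gamma$ and $w_2t^\gamma$. Invert the last two with $k'=\gamma$, substituting the first three results into $\Lambda$.

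In the norm $\sup_{t\le t_0}t^{-\gamma}|\xi|$, the resulting map is bounded at $\xi=0$ and has Lipschitz constant $O(t_0^\gamma)$ on each ball. For small $t_0$ it is therefore a uniform contraction of a suitable ball. Every solution with the stated asymptotics satisfies the same integral equation. This gives existence, uniqueness and smooth dependence. Continuity in $\theta$ follows from the uniform bounds, Arzelà–Ascoli and uniqueness. If $\gamma=2$, the contraction also acts on even holomorphic functions on a disc.

Part (b) is proved in the same way with $D=D_+$ and $U=\log(g/\sigma_+\rho)$. The function $z$ plays the role of $y$, because $2\sigma_+^{-2}(q+2d)=\gamma(\gamma+D_+-1)$. Both $\frac12\log(\kappa_+b^2)$ and $x-x_+$ play the role of $v$. ∎

On $\mathcal P$ we have
$$S=\frac{4(1+d)}{b^2}+\frac{p(p+8)}{f^2}+\frac{q(q+2d)}{g^2}-\frac{2pb^2}{f^4}-d\,r_c,$$
and differentiation gives $S'=-2\sum d_ir_iL_i$. By (2), $H'=S-m^2-H^2$. Hence $E=H^2-|L|^2-S+m(m-1)$ satisfies $E'=-2HE$. For the solutions of Lemma 1, $V^2E\to0$ at the endpoint, so $E=0$. Thus
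$$|L|^2+S=H^2+m(m-1),\qquad H'=-m-|L|^2. \tag{4}$$

A **closed solution** is a positive solution of (2) on some interval $(0,T)$, of type (a) at $0$ and type (b) at $T$. Its parameters are $(\theta,\alpha,\beta)$. For such a solution $H$ has a unique zero $t_*$, and
$$VL_i=\int_0^tV(r_i-m)=-\int_t^TV(r_i-m). \tag{5}$$
In particular,
$$\int_0^TV\Phi/b^2=0. \tag{6}$$

**Lemma 2.** *For $\theta=(1,4a,2\ell)$, a closed solution defines by (1) a smooth Einstein metric on ℂPⁿ.*

*Proof.* Equations (2) and the second equation in (4) are the tangential and normal Einstein equations [EW]. By invariance, the only possible mixed Ricci term pairs $\partial_t$ with the circle direction. It vanishes by the Codazzi equation, since that direction is spanned by a Killing field which is an eigenvector of the shape operator, with eigenvalue constant on each orbit.

Identify the regular part with an open subset of ℂPⁿ by $(t,u,v)\mapsto[u\sin\frac{\pi t}{2T}:v\cos\frac{\pi t}{2T}]$. Near $t=0$, lift to $\mathbb H^{a+1}\times S^{2\ell+1}$, with radial coordinate $t$ and Euclidean metric $\mathbf e$ on the first factor. The forms $t\,dt$ and $t^2\eta_k$ are smooth, and (1) equals
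$$\frac{f^2}{t^2}\mathbf e+\frac{t^2-f^2}{t^4}(t\,dt)^2+\frac{c^2-f^2}{t^4}(t^2\eta_1)^2+\frac{b^2-f^2}{t^4}\sum_{k=2}^3(t^2\eta_k)^2-\frac{2c^2}{t^2}(t^2\eta_1)\eta+c^2\eta^2+g^2h_2.$$
Since $\sigma_-=1$, Lemma 1 shows that all coefficients are smooth functions of $t^2$. At $t=0$ the tensor is $\mathbf e+g^2h_2$, whose kernel is the tangent line to the $S^1$-orbit. So it descends to a smooth metric.

Similarly, near $T$, on $S^{4a+3}\times\mathbb C^{\ell+1}$, it equals
$$\frac{g^2}{\rho^2}\mathbf e+\frac{\rho^2-g^2}{\rho^4}(\rho\,d\rho)^2+\frac{c^2-g^2}{\rho^4}(\rho^2\eta)^2-\frac{2c^2}{\rho^2}(\rho^2\eta)\eta_1+c^2\eta_1^2+b^2(\eta_2^2+\eta_3^2)+f^2h_1,$$
and the same reasoning applies. ∎

## 3. Monotone solutions

A closed solution is **monotone** if $x'>0$, $y'>0$ and $z'<0$ on $(0,T)$. Since $x(0)=y(0)=z(T)=0$, it then satisfies $0<X,Y,Z<1$. The Fubini–Study metric has $x\equiv0$ and is not monotone.

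**Lemma 3.** *Suppose a closed solution has $x'\ge0$, $y'\ge0$, $z'\le0$ and $x\not\equiv0$. Then it is monotone, $w_1,w_2,w_3>0$, and $\Phi>0$ at $t=T$. Every closed solution with sufficiently close parameters is monotone.*

*Proof.* Differentiate (3). Use $X',Y'\le0\le Z'$, $Y\le1$, and $-\Phi_Y=(1+d)(1-X^2)\ge0$. Each of the nonnegative functions $\omega=x',\,y',\,-z'$ then satisfies an inequality
$$\omega''+P_1\omega'+P_0\omega\le0$$
with continuous coefficients. None vanishes identically, so all three are positive by the strong maximum principle.

Near $0$, both $u=x$ and $u=y$ are positive and satisfy $\Delta u\le Pu$, where
$$t^2P\to\gamma(\gamma+D_--1),\qquad tH\to D_-.$$
The function $t^{3\gamma/2}$ satisfies the opposite inequality near $0$. The maximum principle gives $u\ge\varepsilon t^{3\gamma/2}$ for some $\varepsilon>0$. Hence $w_1,w_2>0$. The same argument for $z$ at $T$ gives $w_3>0$.

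The function $\psi(X,Y)$ is strictly increasing in $t$, and $1-X>0$. By (6), $\Phi>0$ at $T$.

Now take a closed solution with nearby parameters. Lemma 1 gives the three required signs on a uniform neighbourhood of $0$, and the signs of $y',z'$ on a uniform neighbourhood of $T$. There we also have $Vx'=\int_t^TV\Phi/b^2>0$. On the remaining compact interval the signs persist by continuous dependence. ∎

The next lemma keeps monotone solutions away from $x\equiv0$.

**Lemma 4.** *Take closed solutions on $(0,T_j)$ whose parameters converge to those of a closed solution on $(0,T)$. Let $\tau_j\le T_j$ with $\tau_j\to T$. Suppose that $u_j\not\equiv0$ is nonnegative and nondecreasing on $(0,\tau_j)$, that*
$$b_j^2\Delta_ju_j=-\Phi(e^{-2u_j},Y_j),$$
*and that $V_ju_j'$ vanishes at $0$ and at $\tau_j$. Then $u_j$ does not tend to $0$ pointwise.*

*Proof.* Suppose it does, and drop the index $j$. For $0\le X\le1$ we have $\psi\le4(1-X)-2Y$, so
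$$\Phi\le4(1-X)^2-(1-X)Y.$$
By Lemma 1, $V/b^2\le K$. On $[t_*,\tau]$, $V$ is decreasing and $b\ge1/K$. Put $\varepsilon=u(\tau)$. On this interval,
$$0\le u'=V^{-1}\int_t^\tau V\Phi/b^2\le K\min(1,\varepsilon^2).$$
The bound $u'\le K$ and pointwise convergence give $\varepsilon\to0$. The bound $u'\le K\varepsilon^2$ then gives $u\ge\varepsilon/2$ on $[t_*,\tau]$. Therefore
$$0=\int_0^\tau V\Phi/b^2\le K\varepsilon^2-\varepsilon/K,$$
which is impossible for small $\varepsilon>0$. ∎

## 4. Compactness

**Proposition 5.** *The set $\mathcal M$ of parameters $(\theta,\alpha,\beta)$ of monotone solutions, with $\theta\in\mathcal P$, is compact.*

*Proof.* Normalize $V(t_*)=1$ and put $\delta(t)=\min(t,T-t)$.

**Step 1: uniform estimates.** For $X,Y,Z\in(0,1]$, the definitions give
$$r_b\ge2/b^2,\qquad r_g\ge2/g^2,\qquad 0<r_c\le r_b+r_g,\qquad |r_f|\le K/b^2.$$
Also $r_f\ge0$ if $p>0$. Thus $S\ge2(r_b+r_g)$. We claim that
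$$0\le r_i\le S/2\quad\text{whenever }d_i>0. \tag{7}$$
Only the case $i=f$, $p>0$, $d=1$ remains. Write $b^2r_f=pX+\varphi$, where $\varphi=X(8-4X-2XY)\ge2X$. Then
$$b^2(S-2r_f)\ge(8-2Y-2\varphi)+p(b^2r_f-2X)\ge8(1-X)^2+(4X^2-2)Y.$$
The last expression is affine in $Y$. It is nonnegative at $Y=0$, and equals $12X^2-16X+6>0$ at $Y=1$. This proves (7).

By (4), $H'\le-m-H^2/m$. Hence $T\le\pi$, $|H|\le m/\delta$ and $V\ge(\delta/\pi)^m$.

On $(0,t_*]$ the function $V$ increases, so (5) and (7) give
$$-K\le L_i\le H/2+K\quad\text{whenever }d_i>0.$$
Summing the inequalities $d_i(L_i+K)(H/2+K-L_i)\ge0$ gives $|L|^2\le H^2/2+mK(H/2+K)$. After enlarging $K$, we get $-H'\le(H+K)^2/2$, and therefore
$$H\ge2/t-K\quad\text{on }(0,t_*]. \tag{8}$$
In the same way, $-H\ge2/\rho-K$ on $[t_*,T)$.

It follows that $t_*,\,T-t_*\ge1/K$ and $V\le K\delta^2$. By (4), $S\le K/\delta^2$. Consequently
$$V|r_i|\le K\quad\text{for all four indices }i. \tag{9}$$

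**Step 2: a limit solution.** Take a sequence of monotone solutions. By (2), (5) and (9), all $L_i$ and $L_i'$ are locally uniformly bounded. Pass to a subsequence such that $\theta_j\to\theta$, $T_j\to T$, and the functions $V,L_i,b^{-2},g^{-2},X,Y,Z$ converge locally uniformly on $(0,T)$.

The last five functions have locally bounded logarithmic derivatives, so each of their limits is either positive or identically zero. The $r_i$ are polynomials in these five functions. By (9) and dominated convergence, (5) and (6) hold in the limit.

In particular $\int Vr_i=m\int V>0$. For $i=b,g$ this gives $b^{-2},g^{-2}>0$. For $i=c$ it shows that $Y$ and $Z$ do not both vanish. Since $Yb^2=Zg^2$, both are positive. Finally, $\Phi(0,Y)>0$, so (6) gives $X>0$.

The limit is thus a positive solution of (2). It satisfies (4)–(6), (8) and the analogue of (8) at $T$, and has $x',y'\ge0\ge z'$.

**Step 3: in the limit, $b/g$ is not constant.** Suppose it is constant. Since $\log(b/g)=y-z$, both $Y$ and $Z$ are constant. By (3), so is $pX^2$. Hence $L_c=L_b=L_g=H/m$, and also $L_f=H/m$ if $p>0$. By (4) and (2), up to a constant factor in $V$,
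$$T=\pi,\qquad V=\sin^mt,\qquad R_c=R_b=R_g=:R,\qquad c^2=\frac{R\sin^2t}{m-1}.$$
If $p>0$, then also $R_f=R$.

Using the limit values, define the constants
$$A_1=Y^2(2+pX^2),\qquad A_2=qZ^2,\qquad \vartheta=(A_1/A_2)^{1/4},\qquad s=\frac p{p+2}.$$
Note that $A_1+A_2=R$. On the $j$-th solution put $u_j=sx+y-\vartheta z$. Then $u_j'>0$, and
$$c^2\Delta u_j=\Theta_j:=s(R_f-R_b)+(R_b-R_c)+\vartheta(R_c-R_g).$$
Regard $\Theta_j$ as a polynomial in $X,Y,Z$. Then
$$\Theta_j'=-e_1x'-e_2y'+e_3z',\qquad e_1=2X\partial_X\Theta_j,\quad e_2=2Y\partial_Y\Theta_j,\quad e_3=-2Z\partial_Z\Theta_j.$$
Direct differentiation shows that these coefficients converge locally uniformly to
$$\begin{aligned}\bar e_1&=s\Big[2R-4(p+2)X^2Y^2\Big(1+\frac d{p+2}-\vartheta\Big)\Big],\\ \bar e_2&=2R-4A_1\Big(1+\frac d{p+2}-\vartheta\Big),\\ \bar e_3&=\vartheta\Big[2R-4A_2\Big(1+\frac dq-\frac1\vartheta\Big)\Big].\end{aligned}$$

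The AM–GM inequality $4\vartheta+\vartheta^{-4}\ge5$ says that $4A_1(\frac32-\vartheta)\le R$. Symmetrically, $4A_2(\frac32-\vartheta^{-1})\le R$. We also have $\frac d{p+2},\frac dq\le\frac12$ and $(p+2)X^2Y^2\le A_1$. Hence
$$\bar e_1\ge sR,\qquad\bar e_2\ge R,\qquad\bar e_3\ge\vartheta R.$$
If $s=0$, then (3) shows that $e_1\ge0$ for every $j$. So in all cases, given $\varepsilon>0$ and a compact subinterval of $(0,\pi)$, we have $\Theta_j'\le-(R-\varepsilon)u_j'$ there for large $j$.

Thus $\phi=V_ju_j'>0$ satisfies
$$(c_j^2V_j^{-1}\phi')'+(R-\varepsilon)V_j^{-1}\phi\le0.$$
Let $\zeta$ be Lipschitz with compact support in $(0,\pi)$. Multiply by $\zeta^2/\phi$, integrate by parts, and use $\phi'\,(\zeta^2/\phi)'\le\zeta'^2$. Letting $j\to\infty$ and then $\varepsilon\to0$ gives
$$(m-1)\int_0^\pi\zeta^2\sin^{-m}t\,dt\le\int_0^\pi\zeta'^2\sin^{2-m}t\,dt.$$
Take $\zeta=(\sin^{m-1}t-\varepsilon)_+$ and let $\varepsilon\to0$. Since $\int_0^\pi\sin^{m-2}t\cos^2t\,dt=\frac1m\int_0^\pi\sin^{m-2}t\,dt$, we obtain $m-1\le(m-1)^2/m$. This is false.

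**Step 4: end values of the limit.** By monotonicity, $X,Y,Z$ have limits at both endpoints. Let $u$ be one of $x,y,z,\log(b/g)$. Then $c^2\Delta u$ also has limits at both endpoints. We claim:

(∗) *If $u$ is bounded near an endpoint, then $c^2\Delta u\to0$ there.*

Indeed, $c^2S\le K$, so (5) and (8) give, for small $t$,
$$\frac1V\int_0^t\frac V{c^2}\ge\frac1{KV}\int_0^tVS\ge\frac HK\ge\frac1{Kt}.$$
If $c^2\Delta u$ had a nonzero limit at $0$, then by (5) $u'$ would have constant sign and $t|u'|$ would be bounded away from zero. So $u$ would be unbounded. The argument at $T$ is the same.

On $[0,1]^3$, $R_b$ is nondecreasing in $X$ and $Y$, and $R_g$ is nondecreasing in $Z$. Thus $c^2\Delta\log(b/g)=R_b-R_g$ is nonincreasing in $t$. By (5) it has integral zero against $V/c^2$, and by Step 3 it is not identically zero. Its two end values are therefore nonzero.

By (∗), $y-z$ is unbounded at both ends. Since $x,y$ are bounded near $0$ and $z$ is bounded near $T$, we get
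$$Z(0+)=0,\qquad Y(T-)=0.$$
Applying (∗) to $y$ at $0$ and to $z$ at $T$, and using (3), we obtain
$$Y(0+)=1,\qquad Z(T-)=1.$$
Applying (∗) to $x$ gives $\Phi(X(0+),1)=0$. If $X(0+)<1$, then $\psi$ starts at $0$ and is nondecreasing and nonconstant, while $1-X>0$. This contradicts (6). Hence $X(0+)=1$.

**Step 5: convergence of the parameters.** Suppose that $M_j=\max(w_1^{1/\gamma},w_2^{1/\gamma},\kappa^{1/2})$ tends to infinity along a subsequence. Multiply $t,c,b,f,g$ by $M_j$. The rescaled solution has $\lambda=m/M_j^2$ and $\max(w_1,w_2,\kappa)=1$.

The uniform estimates of Lemma 1 give a fixed small $\tau>0$ such that $x+y+Z\ge\tau^2/2$ at rescaled time $\tau$. By monotonicity, the original solution satisfies this inequality for all $t\ge\tau/M_j$. So the limit satisfies it on $(0,T)$, contradicting Step 4.

The same argument at $T$, applied to $z+Y$, bounds $w_3$ and $\kappa_+$. Here we use $e^{-2x_+}\le1$.

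Lemma 1 now gives, on uniform intervals, $Z\le K\kappa t^2$ near $0$, and $Y\le K\kappa_+\rho^2$ and $X\le Ke^{-2x_+}$ near $T$. The limits of $X,Y,Z$ are positive. Hence $\kappa,\kappa_+$ are bounded away from $0$, and $x_+$ is bounded.

A subsequence of the parameters therefore converges, and by continuous dependence the limit solution is closed, with the limit parameters. Lemma 4 gives $x\not\equiv0$. By Lemma 3 the limit is monotone. ∎

## 5. The degree

Consider the open set of $(\theta,\alpha,\beta)$ for which both local solutions of Lemma 1 extend to a time where $H=0$, with $S>0$ at that time. These times depend continuously on the parameters, because $H'\le-m$.

At that time record $\log(b/g),\,y,\,x$ and their $t$-derivatives. Let $\mathcal G_\theta(\alpha,\beta)\in\mathbb R^6$ be the left data minus the right data.

At a zero of $\mathcal G_\theta$ all $L_i$ agree, since their differences agree and $H=0$. By (4), the values of $S$ agree. Since $b^2S$ depends only on the ratios, $c,b,f,g$ agree too. Thus zeros of $\mathcal G$ give closed solutions. Conversely, every monotone solution gives a zero.

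By Lemma 3 and Proposition 5, $\mathcal M$ is a compact, relatively open subset of the zero set. Choose a relatively compact open neighbourhood $O$ of $\mathcal M$ whose closure contains no other zeros. By homotopy invariance of the Brouwer degree,
$$\deg(\mathcal G_\theta,O_\theta,0)\ \text{ is independent of }\theta\in\mathcal P, \tag{10}$$
where $O_\theta$ is the slice of $O$ over $\theta$.

We compute this degree at $\theta=(0,0,2)$, where $m=4$ and $V=b^2g^2$. The equations for $b,g$ now involve neither $c$ nor $f$, and the equation for $y$ does not involve $x$. So $\mathcal G$ is triangular, with planar blocks
$$\mathcal G_1(\kappa,\kappa_+),\qquad\mathcal G_2(\kappa,\kappa_+;w_2,w_3),\qquad\mathcal G_3(\kappa,\kappa_+,w_2,w_3;w_1,x_+).$$

### The first block

Put $\mu=b''/b+1$ and $k=L_bL_g+1$. By (4), $g''/g+1=-\mu$. The equations for $b$ and $g$ read
$$2/b^2=\mu+L_b^2+2k+1,\qquad 2/g^2=-\mu+L_g^2+2k+1.$$
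Differentiating $k$ and the first of these equations gives
$$k'=-(L_b-L_g)\mu-(L_b+L_g)k,\qquad\mu'=-2(L_b+L_g)\mu-2(L_b-L_g)k. \tag{11}$$
Hence
$$(b^3g^3\mu k)'=-b^3g^3(L_b-L_g)(\mu^2+2k^2).$$
By Lemma 1, $\mu,k=O(1/\delta)$, so $b^3g^3\mu k$ vanishes at both ends. A monotone solution has $L_b>L_g$, and therefore $\mu=k=0$. This forces
$$b=\sqrt2\sin t,\qquad g=\sqrt2\cos t,\qquad T=\pi/2,$$
and these functions do solve the equations.

This zero of $\mathcal G_1$ is nondegenerate. To see this, take a vector in the kernel of $d\mathcal G_1$ and denote the corresponding variations by dots. The variations $(\dot\mu,\dot k)$ on the two halves match at $t_*$. They are unaffected by time translations, since $\mu=k=0$. They solve (11) and are $O(1/\delta)$, so they vanish by the same identity.

On the left half this gives $\dot b''=-\dot b$ with $\dot b=O(t^2)$, so $\dot b=0$. Then $\dot k=0$ gives $\dot L_g=0$, and the equation for $g$ gives $\dot g=0$. Thus $\dot\kappa=0$. Symmetrically, $\dot\kappa_+=0$.

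### The second block

With these $b$ and $g$, the equation for $y$ is
$$\Delta y=\frac{2(1-e^{-2y})}{b^2}-\frac{2b^2e^{-2y}}{g^4}.$$
Substitution shows that $y=\log(1+\tan t)$ is a solution. It has $z=\log(1+\cot t)$, $w_2=w_3=1$ and $y'>0>z'$.

The right side is increasing in $y$. So the difference $u$ of two distinct left solutions has $uu'>0$ at $t_*$, whereas the difference of two distinct right solutions has $uu'<0$ there. Hence $\mathcal G_2$ is injective in $(w_2,w_3)$. Its zero is unique and has local degree ±1.

### The third block

**Lemma 6.** *Let $p=0$, and fix $c,b,g$ from a closed solution with $y'>0>z'$. The zeros of $(w_1,x_+)\mapsto\mathcal G_3$ that have $x'>0$ form a compact set of total degree ±1.*

*Proof.* Replace $x$ by $\max(x,-1)$ inside $\Phi$. This changes nothing near the zeros in question, and makes $\Phi$ bounded and Lipschitz in $x$. The left solution $x_w$ with $w_1=w>0$ then exists on $(0,T)$. Put
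$$J_w=Vx_w'=-\int_0^tV\Phi/b^2,\qquad I(w)=J_w(T).$$
On $[t_*,T)$ we have $J_w=I(w)+O(\rho V)$. Thus $x_w$ gives a closed solution exactly when $I(w)=0$.

*Reduction to $I$.* For any solution $x$, put
$$J=Vx',\qquad\Gamma(t)=\int_{t_*}^tV^{-1},\qquad A=x-\Gamma J.$$
Since $V$ decreases on $[t_*,T)$, both $J'$ and $A'=-\Gamma J'$ are uniformly bounded there. The left value minus the right value of $(A,J)(\tau)$, for $\tau\in[t_*,T]$, is therefore a homotopy of maps of $(w,x_+)$. Its zero set does not depend on $\tau$. It joins $\mathcal G_3$, up to a positive factor in one component, to
$$(w,x_+)\mapsto(A_w(T)-x_+,\ I(w)).$$
So it suffices to show that $I$ has degree ±1 near
$$W=\{w>0:\ x_w'>0\text{ on }(0,T),\ I(w)=0\}.$$

As in Lemma 3, $x_w'\ge0$ implies $x_w'>0$. Hence $(0,\infty)$ is the disjoint union of $W$ and the open sets
$$\Omega_+=\{w:\ x_w'>0\text{ on }(0,T),\ I(w)>0\},\qquad\Omega_-=\{w:\ x_w'<0\text{ somewhere}\}.$$

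*Near $W$, we have $I<0$ on $\Omega_-$.* Let $w_0\in W$. By Lemma 3 there is $\varepsilon>0$ such that $\Phi>0$ whenever $x\ge x_{w_0}(T)-\varepsilon$ and $t\ge T-\varepsilon$.

If $I(w)\ge0$, then $x_w'\ge-K\rho$ on $[t_*,T)$. Fix $\tau$ close to $T$. For $w$ close to $w_0$ with $I(w)\ge0$, it follows that $x_w\ge x_{w_0}(T)-\varepsilon$ on $[\tau,T)$. Hence $J_w=I(w)+\int_t^TV\Phi/b^2>0$ there. On $(0,\tau]$ we have $x_w'>0$ by Lemma 1 and continuity. So $w\notin\Omega_-$.

*Small $w$ lie in $\Omega_+$.* Otherwise, along a sequence $w\to0$, the function $J_w$ has a first zero $\tau_w\in(0,T]$. On each interval $(0,t_1]$ with $t_1<T$, we have $x_w\to0$ uniformly, while $\psi(1,Y)=-4Y$ is negative and bounded away from zero. So $J_w$ increases there for small $w$, and $\tau_w\to T$. This contradicts Lemma 4.

*Large $w$ lie in $\Omega_-$.* Otherwise $x_w'\ge0$ along a sequence $w\to\infty$. Rescaling as in Step 5 gives $\varepsilon>0$ and $t_w\to0$ with $x_w(t_w)\ge\varepsilon$. Since $J_w$ is uniformly bounded, a subsequence of $e^{-2x_w}$ converges locally uniformly to a nonincreasing function $X\le e^{-2\varepsilon}$.

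Suppose $\psi(X(0+),1)<0$. Then $X(0+)>0$, so $x=-\frac12\log X$ is bounded near $0$. But there
$$x'=-V^{-1}\int_0^tV\Phi/b^2\ge\frac1{Kt},$$
which is impossible. Hence $\psi(X(0+),1)\ge0$, and so $\Phi(X,Y)>0$ on $(0,T)$. Then $J_w(t_*)<0$ for large $w$, a contradiction.

It follows that $W$ is nonempty and compact. Consider the continuous function equal to $\pm\operatorname{dist}(w,W)$ on $\Omega_\pm$ and to $0$ on $W$. It is positive for small $w$, negative for large $w$, and has the same sign as $I$ near $W$. So $I$ has degree −1 near $W$. ∎

To combine the blocks, use a small product neighbourhood of the monotone zeros. In $\mathcal G_2$ and $\mathcal G_3$, move the variables of the earlier blocks linearly to their values at the zero. This homotopy does not change the zero set, so the degree is the product of the three degrees.

The degree (10) is therefore ±1. **Hence a monotone solution exists at $\theta=(1,4a,2\ell)$ for all $a,\ell\ge1$.**

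## 6. The case ℓ = 0

Now use the path $\theta=(1,p,0)$, $0\le p\le4a$. Omit $g,z,\kappa,w_3$, and set $Z=0$. The condition at $T$ becomes
$$\log(c/\rho)=O(\rho^2),\qquad\log(\kappa_+b^2)=O(\rho^2),\qquad x=x_++O(\rho^2).$$
Lemma 1(b) holds with the same proof, using $U=\log(c/\rho)$ and $D=1$. Identity (4) holds, since $E=O(1)$ and $V=O(\rho)$ at $T$. The first equality in (5) holds for all $i$, and the second for $i=b,f$. In particular (6) holds.

Lemmas 2, 3, 4 and 6 hold with the same proofs; in the last formula in the proof of Lemma 2, put $g=c$. The matching map now takes values in $\mathbb R^4$. It remains to prove compactness and to treat the $(c,b)$-block.

### Compactness

We first bound $b(T)$ from below for monotone solutions. During this argument, primes, $L_i$ and $H$ refer to the variable $\rho$.

Normalize $V'(0)=1$. Since $H'=S-m^2-H^2\ge-m^2-H^2$, there is a uniform $\rho_0>0$ such that $V$ increases and $V\ge\rho/2$ on $(0,\rho_0]$. By (5), $L_b\ge-m\rho$ and $pL_f\ge-pm\rho$ there.

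The function $\omega=c(L_c-L_b)$ is positive by monotonicity, and $\omega(0)=1$. By (3),
$$(V\omega/c)'\le-4V(1-Y)/b^2,\qquad Y'=2c\,\omega/b^2. \tag{12}$$
Consequently $(\omega^2)'\le2K\rho\,\omega^2-4(1-Y)Y'$. Integration gives $4Y-2Y^2\le e^{K\rho_0^2}$. After shrinking $\rho_0$ uniformly, we have $Y\le\frac12$ on $(0,\rho_0]$. Integrating the inequality in (12) now gives
$$\int_0^{\rho_0}\frac\rho{b^2}\,d\rho\le1. \tag{13}$$

Wherever $b'>0$, the equation $b''/b=r_b-m-L_b(L_c+L_b+pL_f)$ gives
$$bb''\le K-b'^2+Kbb'.$$
Suppose the end value $b_T=\kappa_+^{-1/2}$ is at most $1$. Since $b'(0)=0$, this inequality gives a uniform bound $b'\le K_1$ as long as $b\le2$. After shrinking $\rho_0$ again, $b\le b_T+K_1\rho$ on $(0,\rho_0]$. With (13), this yields $b_T\ge1/K$.

Thus $\kappa_+$ is bounded, and Lemma 1(b) gives uniform control near $T$. Step 1 of Proposition 5 applies on $(0,t_*]$, and (4) bounds $S$ on the remaining interval. So (9) holds with the normalization $V(t_*)=1$.

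Step 2 then goes through. The limit of $Y$ is positive because $b^{-2}>0$ and $c$ is comparable to $\rho$ near $T$. Step 3 is not needed, since $Y\le K\rho^2$ already gives $Y(T-)=0$. The argument of Step 4 at $t=0$ gives $Y(0+)=X(0+)=1$. Step 5 completes the proof of compactness.

### The $(c,b)$-block at $p=0$

Here $m=3$. Equation (4) and the equation for $c$ give
$$b''/b-L_bL_c+c^2/b^4=0.$$
With $ds=c\,dt$, this says $b_{ss}=-b^{-3}$. Put $\nu=bb_s$. Then $\chi=\nu_s$ is constant, and $\nu^2=1+\chi b^2$. For $Q=b^2c^2$, the equation for $b$ becomes
$$\nu Q_s-\chi Q=4b^2-3b^4. \tag{14}$$
The left solutions are therefore
$$b^2=2s+\chi s^2,\qquad Q=s^2(4-4s-\chi s^2),\qquad\chi=4w_2-1.$$
At a zero $s_1>0$ of $Q$ with $b>0$, the slope of $c$ is $c'=Q_s/(2b^2)=-s_1$. So the solution is closed exactly when $s_1=1$, that is, when $\chi=0$. It then has $Y=1-s$, so $y'>0$.

Near this solution, (14) is a regular linear equation, since $\nu$ is close to $1$. Hence $\chi$ and the slope $c'$ at the next zero of $Q$ are smooth functions of the matching data.

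* Along the left family, the slope has derivative $\frac14$ with respect to $\chi$ at $\chi=0$.
* Along the right family, the slope is constantly $-1$. At the endpoint, (14) gives $\nu=\frac32b_T^2-2$. So $\chi=(\nu^2-1)/b_T^2$ has nonzero derivative at $b_T^2=2$.

The two curves of matching data therefore meet transversally, and this block has degree ±1. By Lemma 6 and (10), a monotone solution exists at $\theta=(1,4a,0)$.

## 7. Proof of the Theorem

By Sections 5 and 6 and Lemma 2, for every $a\ge1$ and $\ell\ge0$ there is an invariant Einstein metric $\mathbf g_a$ on ℂPⁿ, with Einstein constant $m>0$, for which $f/b$ is strictly increasing.

**Inhomogeneity.** By [Z], a homogeneous Einstein metric on ℂPⁿ is homothetic to the Fubini–Study metric or to Ziller's metric. In both, every geodesic is an orbit of a one-parameter group of isometries (see [Ta] and [CR, §6.2]). So the Jacobi operator has constant spectrum along each geodesic.

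Suppose $\mathbf g_a$ is homogeneous. Along a normal geodesic, the continuous eigenvalues $-b''/b$ and $-f''/f$ are then constant. Both $b$ and $f$ vanish at $0$ with derivative $1$, are positive on $(0,T]$, and have derivative $0$ at $T$. Hence
$$b=f=\frac{2T}\pi\sin\frac{\pi t}{2T}.$$
This contradicts the strict monotonicity of $f/b$.

**The metrics are distinct.** The identity component of the isometry group of $\mathbf g_a$ is not transitive, and it contains a group acting with cohomogeneity one. The two groups therefore have the same orbits. So the pair of singular orbits ℂP^ℓ and ℂP^{2a+1} is determined by the metric.

The orbit ℂP^ℓ is a point or carries a multiple of the Fubini–Study metric. The metric induced on ℂP^{2a+1} has two Ricci eigenvalues, whose difference is $\Phi(X(T),0)/b(T)^2$. This is positive by Lemma 3. Thus ℂP^{2a+1} is the only singular orbit whose induced metric is not Einstein, and its dimension determines $a$.

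Finally, the metrics of [CR] are also inhomogeneous and of cohomogeneity one, and they have ℝPⁿ as a singular orbit. Since ℝPⁿ is not simply connected, none of them is homothetic to any $\mathbf g_a$.

For given $n\ge4$, the admissible values are $a=1,\dots,\lfloor n/2\rfloor-1$. This completes the proof. ∎

## References

[AGG] A. L. A. de Araujo, B. Grajales, L. Grama, *Cohomogeneity one Einstein metrics on complex projective spaces*, arXiv:2605.28539.

[Be] A. L. Besse, *Einstein Manifolds*, Springer, 1987.

[Bö] C. Böhm, *Inhomogeneous Einstein metrics on low-dimensional spheres and other low-dimensional spaces*, Invent. Math. 134 (1998), 145–176.

[Br] K. Broder, *Cohomogeneity-one Einstein metrics on closed 4-manifolds*, arXiv:2605.24859.

[Chi] H. Chi, *Einstein metrics of cohomogeneity one with S^{4m+3} as principal orbit*, arXiv:2009.03500.

[CR] G. Cao-Labora, A. Rodríguez-Vázquez, *Inhomogeneous Einstein metrics on complex projective spaces*, arXiv:2608.16880.

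[EW] J.-H. Eschenburg, M. Y. Wang, *The initial value problem for cohomogeneity one Einstein metrics*, J. Geom. Anal. 10 (2000), 109–137.

[Ta] H. Tamaru, *Riemannian g.o. spaces fibered over irreducible symmetric spaces*, Osaka J. Math. 36 (1999), 835–851.

[VVV] A. I. Volpert, Vit. A. Volpert, Vl. A. Volpert, *Traveling Wave Solutions of Parabolic Systems*, Transl. Math. Monogr. 140, AMS, 1994.

[Z] W. Ziller, *Homogeneous Einstein metrics on spheres and projective spaces*, Math. Ann. 259 (1982), 351–358.
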